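\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\pD}[1]{{}^{p}D^{\le #1}}
\newcommand{\kron}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}
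\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\title[A Lindel\"of-type bound for metaplectic $L$-functions]{A Lindel\"of-type Bound for Half Integral Weight and Metaplectic $L$-functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a cusp form on the $n$-fold metaplectic cover of $\SL_2$ over $\mathbb{F}_q(t)$; the case $n=2$ is that of half integral weight. The twisted series $L(s,f,\chi)$ in general has no Euler product, and Hoffstein has conjectured that series of this kind nevertheless obey the Lindel\"of hypothesis. We prove that $L(s,f,\chi)\ll_f|Q|^{14/\log_2q}$ on the critical line, for every primitive character $\chi$ of squarefree conductor $Q$. This gives the conjectured bound $|Q|^{\varepsilon}$ as soon as $q\ge 2^{14/\varepsilon}$, for all covers and in every characteristic.
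\end{abstract}

\maketitle

\section{Introduction}

A Dirichlet series whose coefficients are bounded on average, and which has a functional equation of conductor $\mathfrak q$, is $O(\mathfrak q^{1/4+\varepsilon})$ at the central point. This is the convexity bound. The Lindel\"of hypothesis asks to replace $1/4$ by $0$. For the usual $L$-functions it follows from the Euler product and the Riemann hypothesis, and over function fields it is therefore a theorem. Without an Euler product it can fail completely: Conrey and Ghosh \cite{CG} observed that $\sum d(m)\cos(2\pi m/Q)m^{-s}$ attains the convexity bound.

The Mellin transforms of half integral weight forms, and more generally of forms on the $n$-fold cover of $\GL_2$, lie between these two situations. They have no Euler product, but the forms do admit Hecke operators. Hoffstein conjectured that this is enough for a Lindel\"of hypothesis; see \cite{HK} and \cite{Kir}. As evidence, K\i ral \cite{Kir} proved that a fixed half integral weight cusp form satisfies
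\[
L(\tfrac12,f,\chi)\ll Q^{\frac38+\frac\theta4+\varepsilon}
\]
for primitive $\chi$ modulo $Q$. Here $\theta$ is an admissible exponent towards the Ramanujan conjecture, and the convexity exponent is $1/2$. There are also subconvex bounds for a double Dirichlet series \cite{Blo} and in the weight aspect \cite{CTWZ}, and the second moment over $\chi$ is known for prime moduli \cite{DZ}. We know of no individual bound for these twists that comes near the conjecture, even one conditional on the generalized Riemann hypothesis.

In this paper we obtain such a bound over the field $\mathbb F_q(t)$. Let $n\mid q-1$, and let $f$ be a cusp form of level $N$ on the $n$-fold cover of $\SL_2$. Let $A(m)$ be its Fourier coefficients, normalized to be bounded in mean square; the definitions are in Section \ref{sec:notation}. Put $|m|=q^{\deg m}$ and
\[
L(s,f,\chi)=\sum_{m\text{ monic}}\frac{A(m)\chi(m)}{|m|^s}.
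\]

\begin{theorem}\label{thm:main}
Let $\chi$ be a primitive Dirichlet character of squarefree conductor $Q$. Then $L(s,f,\chi)$ is a polynomial in $q^{-s}$ of degree at most $2\deg Q+O_f(1)$, and
\[
L(s,f,\chi)\ll_f|Q|^{14/\log_2q}\qquad\text{for }\operatorname{Re}(s)=\tfrac12 .
\]
Moreover, for every $d\ge0$,
\[
\sum_{\substack{m\text{ monic}\\ \deg m=d}}A(m)\chi(m)\ll_f q^{d/2}\,|Q|^{14/\log_2q}.
\]
If $(Q,N)=1$ and $\overline\chi$ is not the $n$-th power residue symbol modulo $Q$, then $14$ may be replaced by $8$.
\end{theorem}

\begin{remark}
The exponent does not depend on $n$, on $N$ or on the characteristic. It is below the Weyl exponent $1/3$ when $q>2^{42}$, and it tends to $0$ as $q$ grows. The field is fixed while $\deg Q\to\infty$. The theorem falls short of the full conjecture in three ways: for a given $q$ the exponent is positive, the conductor must be squarefree, and nothing is proved over number fields.
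\end{remark}

For $n=1$ a bound of this strength follows from the work of Drinfeld and Deligne, through the Euler product. Metaplectic forms over $\mathbb F_q(t)$ were studied by Hoffstein \cite{Hof}. For $n=2$, Altu\u g and Tsimerman \cite{AT} bounded the individual coefficients by means of a Waldspurger formula. That formula determines $|A(m)|$ and says nothing about cancellation between different $m$. Exponents of the shape $C/\log q$ occur in the work of Sawin and Shusterman \cite{SS1,SS2} on short sums of periodic trace functions, but $A(m)$ is not periodic.

\subsection{A sketch of the approach}
In Section \ref{sec:dual} we apply the functional equation and break $f$ into finitely many Poincar\'e series. This leaves exponential sums in $O(\deg Q)$ variables. In Section \ref{sec:sheaf} we express them through a sheaf on a moduli stack of rank two bundles on $\PP^1$. As in \cite{Dri}, the Fourier coefficients become a Fourier transform on a space of extensions. As in \cite{Lys}, the cover is accounted for by the determinant of cohomology.

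Square root cancellation amounts to the vanishing of cohomology above the middle degree, up to a bounded error. Following the strategy of \cite{SS1}, we deduce this from Artin's affine theorem. We must show that our complex is the full direct image from the complement of a hyperplane $m(\alpha)=0$, where $Q(\alpha)=0$, except on a set of bounded dimension.

The obstructions to this are Higgs fields, as in the microlocal study of Whittaker coefficients \cite{FR,NT}. In the natural compactification there are too many of them, because they occur whenever $m$ has a double zero at a root of $Q$. The main new step is in Section \ref{sec:higgs}. We change the compactification, in a way that depends on $m$, by inserting a line of Hecke modifications at each such root. (Related modifications of extension spaces appear in \cite{Ber}.) A Higgs field can then exist only if all but boundedly many zeros of $m$ are roots of $Q$. It is here that the Hecke correspondences are used. Since $f$ is fixed, it need not be an eigenform.

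The vanishing is proved in Section \ref{sec:vanishing}. In Section \ref{sec:count} we count Frobenius eigenvalues by the method of Katz \cite{Ka2}, and in Section \ref{sec:final} we prove Theorem \ref{thm:main}.

\section{Notation}\label{sec:notation}

Let $k=\mathbb F_q$ have characteristic $p$, and let $k_\nu$ be its extension of degree $\nu$. Put $F_\infty=k((1/t))$ and $\cO_\infty=k[[1/t]]$. The degree and the leading coefficient $\lc$ are defined on $F_\infty^\times$. Fix a nontrivial additive character $\psi$ of $k$ and set $e(\theta)=\psi(\res\theta)$, where $\res\theta$ is the coefficient of $t^{-1}$. Fix a character $\zeta$ of $k^\times$ of order $n$. For coprime polynomials $a,c$ with $c\ne0$ put
\[
\Res(a,c)=\prod_{c(\beta)=0}a(\beta),\qquad \kron ac=\zeta(\Res(a,c)),
\]
with roots counted according to multiplicity. This is the $n$-th power residue symbol. For a character $\xi$ modulo $Q$, primitive or not, let
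\[
g(m,\xi)=\sum_{x\in(k[t]/Q)^\times}\xi(x)e(mx/Q).
\]

The Hilbert symbol on $F_\infty^\times$ is
\[
(v,w)=\zeta\big((-1)^{\deg v\deg w}\lc(v)^{\deg w}\lc(w)^{-\deg v}\big).
\]
For $g=\sm a{a'}c{c'}\in G=\SL_2(F_\infty)$, let $X(g)=c$ if $c\neq0$ and $X(g)=c'$ otherwise. The $n$-fold cover $\tilde G$ is $G\times\mu_n$, with multiplication twisted by Kubota's cocycle \cite{Kub}
\[
\sigma(g,g')=\left(\frac{X(gg')}{X(g)},\frac{X(gg')}{X(g')}\right).
\]
We write $g$ for $(g,1)$. The groups $K_l=\{g\equiv1\bmod t^{-l}\cO_\infty\}$, $l\ge1$, are then subgroups of $\tilde G$, and they form a basis of neighborhoods of the identity. For $\gamma\in\SL_2(k[t])$ with first column $(a,c)$, put $\gamma^*=(\gamma,\kron ac)$ if $c\ne0$ and $\gamma^*=(\gamma,1)$ otherwise. The map $\gamma\mapsto\gamma^*$ is a homomorphism, by the reciprocity law. Set
\[
u(\theta)=\sm1\theta01,\qquad \tau_r=\diag(t^{-r},t^r).
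\]
The cocycle is trivial when either argument is of the form $u(\theta)$.

An automorphic form of level $N$ is a function $f$ on $\tilde G$, right invariant under some $K_l$, such that $f((1,\varsigma)\gamma^*g)=\varsigma f(g)$ for $\varsigma\in\mu_n$ and $\gamma\in\Gamma(N)$. It has an expansion
\[
f(u(N\theta)g)=\sum_{m\in k[t]}W_m(g)e(m\theta).
\]
It is a cusp form if $W_0$ vanishes identically for all left translates of $f$ by $\SL_2(k[t])^*$. A cusp form has compact support modulo $\Gamma(N)$. Since $\tau_ru(\theta)=u(t^{-2r}\theta)\tau_r$, we have
\begin{equation}\label{eq:support}
W_m(\tau_r)=0\qquad\text{if }\deg m>2r+l+\deg N-2 .
\end{equation}
We define $A(m)=|m|^{1/2}W_m(\tau_r)$ with $r=\lfloor\frac12\deg m\rfloor$. Parseval's identity gives $\sum_{\deg m=d}|A(m)|^2\ll_f q^d$. Any right translate of $f$ is again a cusp form, so the choice of $\tau_r$ is no restriction.

We use constructible $\overline{\mathbb Q}_\ell$-complexes, with $\ell\ne p$ and a fixed isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. The rank one sheaf attached to a character $\xi$ is $\cL_\xi$. A complex lies in $\pD b$ if its $i$-th cohomology sheaf has support of dimension at most $b-i$ for every $i$. We need the following facts; see \cite[\S\S4.1--4.2]{BBD} and \cite[1.3.2.3]{Lau}.
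\begin{itemize}
\item[(P1)] If $\pi$ has fibers of dimension at most $a$, then $R\pi_!$ and $\pi^*$ take $\pD b$ to $\pD{b+a}$. If $\pi$ is smooth and surjective of relative dimension $a$, then $\pi^*\mathcal C\in\pD{b+a}$ implies $\mathcal C\in\pD b$.
\item[(P2)] If $\pi$ is affine, then $R\pi_*$ preserves $\pD b$. The unshifted Fourier transform on a vector bundle of rank $a$ takes $\pD b$ to $\pD{b+a}$.
\item[(P3)] For a closed immersion $\ii$, the functor $\ii^!$ commutes with smooth pullback, proper direct image, external tensor product, and tensor product with a lisse sheaf.
\end{itemize}
Sheaves on stacks are understood as in \cite{LO}. Our assertions about them are local, so the stack may always be replaced by a smooth atlas.

\section{The Dual Sum}\label{sec:dual}

Until the proof of Theorem \ref{thm:main}, $Q$ is monic, squarefree, prime to $N$, and of degree $D\ge1$. The heart of the paper is the following estimate, which is proved in Section \ref{sec:final}.

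\begin{prop}\label{prop:main}
Let $f$ be a cusp form of level $N$. Let $\xi=\prod_{P\mid Q}\xi_P$ be a character modulo $Q$ with $\xi_P\ne\kron\cdot P$ for every prime $P\mid Q$. For all integers $r\le D$,
\[
\sum_{m\ne0}g(m,\xi)W_m(\tau_r)\ll_f D\,C^D|Q|^{1/2},
\]
where $C=2^{13}$ if $\xi$ is principal and $C=192$ otherwise.
\end{prop}

The hypothesis on $\xi$ is exactly what the functional equation provides.

\begin{lemma}\label{lem:fe}
Let $\chi$ be primitive modulo $Q$, put $\xi=\chi\kron\cdot Q$, and let $d\geq0$. There is a cusp form $\tilde f$ of level $N$, taken from a finite set depending only on $f$, whose Fourier coefficients $\tilde W_m$ satisfy
\[
\Big|\sum_{\substack{m\text{ monic}\\ \deg m=d}}A(m)\chi(m)\Big|=\frac{q^{d/2}}{|Q|^{1/2}}\Big|\sum_{m\ne0}g(m,\xi)\tilde W_m(\tau_{D-\lfloor d/2\rfloor})\Big| .
\]
\end{lemma}

\begin{proof}
Write $d=2r+\epsilon$ with $\epsilon\in\{0,1\}$. Choose a Schwartz--Bruhat function $\phi$ such that $y\mapsto\int\phi(x)e(xy/N)\,dx$ is the characteristic function of $t^\epsilon(1+t^{-1}\cO_\infty)$. Put $f_\epsilon(g)=\int\phi(x)f(gu(x))\,dx$. The $m$-th coefficient of $f_\epsilon$ at $\tau_r$ is $W_m(\tau_r)$ if $m$ is monic of degree $d$, and zero otherwise. Hence the sum on the left equals
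\[
\frac{q^{d/2}}{g(1,\overline\chi)}\sum_{x\in(k[t]/Q)^\times}\overline\chi(x)f_\epsilon(u(Nx/Q)\tau_r),
\]
and $|g(1,\overline\chi)|=|Q|^{1/2}$. Choose $x'$ with $N^2xx'\equiv-1\bmod Q$, and let $\gamma_x=\sm{Nx'}{*}{Q}{-Nx}\in\SL_2(k[t])$. Its class modulo $N$ is independent of $x$. Therefore $f_\epsilon(g)=f'(\gamma_x^*g)$ for a left translate $f'$ of $f_\epsilon$ that is independent of $x$. In $G$ we have
\[
\gamma_xu(Nx/Q)\tau_r=u(Nx'/Q)\tau_{D-r}\kappa,\qquad \kappa=\sm0{-t^D/Q}{Q/t^D}0\in\SL_2(\cO_\infty).
\]
The cocycles involved do not depend on $x$. So the same identity holds in $\tilde G$, with $\gamma_x^*$ on the left and a factor $\varsigma\kron{x'}Q$ on the right, where $\varsigma\in\mu_n$ is independent of $x$. Put $\tilde f(g)=f'(g\kappa)$; there are finitely many possibilities for this function. As $\overline\chi(x)=\chi(-N^2)\chi(x')$, the sum over $x$ has the same modulus as $\sum_{x'}\xi(x')\tilde f(u(Nx'/Q)\tau_{D-r})$. Now insert the Fourier expansion of $\tilde f$, which has no constant term.
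\end{proof}

We next replace $f$ by Poincar\'e series. Every element of $G$ can be written as $\gamma_0^{-1}g_0$, where $\gamma_0\in\SL_2(k[t])$ and
\[
g_0=\tau_j\kappa_0,\qquad j\ge0,\qquad \kappa_0\in\SL_2(\cO_\infty).
\]
We may assume that the lower left entry of $\kappa_0$ is a unit, after multiplying $g_0$ on the left by $\sm10{t^{2j}}1$ if necessary. On the support of $f$ the integer $j$ is bounded. Take $l$ so large that $f$ is $K_l$-invariant and that $l>2j$ for all such $j$. Then $g_0K_lg_0^{-1}\cap\SL_2(k[t])$ is trivial. Define
\begin{equation}\label{eq:Phi}
\Phi(\theta)=\sum_{\substack{\gamma\in\SL_2(k[t]),\ \gamma\equiv\gamma_0\bmod N\\ \gamma u(N\theta)\tau_r\in g_0K_l}}\kron ac ,
\end{equation}
where $(a,c)$ is the first column of $\gamma$. The sum has at most one term. In it $\deg a\le r-j$ and $\deg c=r+j$, and $\lc(c)$ is determined by $g_0$.

\begin{lemma}\label{lem:pieces}
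The function $\theta\mapsto f(u(N\theta)\tau_r)$ is a linear combination of $O_f(1)$ functions \eqref{eq:Phi}, with coefficients $O_f(1)$, uniformly in $r$.
\end{lemma}

\begin{proof}
The support of $f$ lies over finitely many double cosets $\Gamma(N)\gamma_0^{-1}g_0K_l$. For $g$ over one of them and $\gamma$ as in \eqref{eq:Phi}, we have $f(g)=f((\gamma_0^*)^{-1}\gamma^*g)$. The cocycle is trivial on $\{g_0\}\times K_l$. So this value is $f((\gamma_0^*)^{-1}g_0)$ times the $\mu_n$-component of $\gamma^*g$. For $g=u(N\theta)\tau_r$ that component is $\kron ac(t^{-r},ct^{-2r})$, and the Hilbert symbol depends only on $r$ and $g_0$.
\end{proof}

\section{The Automorphic Sheaf}\label{sec:sheaf}

Fix $\gamma_0,g_0,l$ as above. Let $\fn$ be the divisor on $\PP^1$ consisting of the zeros of $N$ together with $l\cdot\infty$. Put
\[
\delta=\deg\fn=\deg N+l>2j,\qquad M=2r+\delta-2,
\]
and assume that $r>\delta$. Let $V$ be the space of polynomials of degree at most $M$, and put $V^\circ=V\smallsetminus\{0\}$. The dual of $V$ under $\langle m,\theta\rangle=\res(m\theta)$ is
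\[
V^*=F_\infty/(k[t]+t^{-M-2}\cO_\infty),
\]
and $\Phi$ is a function on $V^*$. We regard $V$ and $V^*$ as affine spaces over $k$. Let $\mathbb T$ be the torus with $\mathbb T(k_\nu)=(k_\nu[t]/Q)^\times$. Define $\Phi_\nu$ and $\xi_\nu$ over $k_\nu$ by composing $\zeta$ and $\xi$ with the norm. Put
\[
T(\nu)=\sum_{x\in\mathbb T(k_\nu)}\xi_\nu(x)\Phi_\nu(x/Q),\qquad
T_0(\nu)=q^{-\nu(M+1)}\sum_{x\in\mathbb T(k_\nu)}\xi_\nu(x)\sum_{\theta\in V^*(k_\nu)}\Phi_\nu(\theta).
\]
The contribution of $\Phi$ to the sum in Proposition \ref{prop:main} is $T(1)-T_0(1)$.

Let $\cB$ be the smooth stack of rank two bundles $E$ of degree zero on $\PP^1$, with a trivialization along $\fn$, such that $H^1(E(r-1))=0$. Let $\tilde\cB\to\cB$ be the $\Gm$-torsor of generators $\omega$ of $\det H^0(E(r-1))$. We specify a bundle by a lattice $g_\beta\cO_\beta^2$ at each point $\beta$. For $\beta\in\fn$ the matrix $g_\beta$ also gives the trivialization. We take $g_\beta=1$ unless something else is said.

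Let $E_0\cong\cO(-j)\oplus\cO(j)$ be given by $g_\infty=g_0$, and by $g_\beta=\gamma_0$ at the zeros of $N$. It has no nontrivial automorphism preserving the trivialization, as $l>2j$. Let $H$ be the group of invertible diagonal matrices over $\cO_\fn$, which is smooth of dimension $2\delta$. For $\theta\in V^*$ and $h\in H$, let $E_{\theta,h}$ be given by
\[
g_\infty=u(N\theta)\tau_rh,\qquad g_\beta=h\ \text{ at the zeros of }N .
\]
Different representatives of $\theta$ give canonically isomorphic objects. The bundle $E_{\theta,h}$ is an extension of $\cO(r)$ by $\cO(-r)$. Projection to the second coordinate therefore identifies $H^0(E_{\theta,h}(r-1))$ with the polynomials of degree less than $2r$. This gives a generator $\omega_{\rm st}$ of the determinant.

The isomorphisms $E_{\theta,1}\to E_0$ are the matrices $\gamma$ in \eqref{eq:Phi}. Under such an isomorphism the projection becomes
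\[
(P_1,P_2)\mapsto aP_2-cP_1,\qquad \deg P_1<r-j,\quad \deg P_2<r+j .
\]
Its determinant is Sylvester's, namely $\pm\lc(c)^{r-j}\Res(a,c)$. Hence there is a generator $\omega_0$ for $E_0$ with $\gamma^{-1}\omega_0=\Res(a,c)\,\omega_{\rm st}$ for all these $\gamma$. Let $\cW$ be the direct image with compact supports of $\cL_\zeta$ under
\[
\Gm\to\tilde\cB,\qquad \epsilon\mapsto(E_0,\epsilon^{-1}\omega_0).
\]
Multiplying $\omega$ by $\epsilon$ twists $\cW$ by $\cL_{\overline\zeta}(\epsilon)$. Let $\cF$ be the pullback of $\cW$ to $V^*\times H$ under $(\theta,h)\mapsto(E_{\theta,h},\omega_{\rm st})$. It is a sheaf, pointwise pure of weight zero. Its restriction $\cF_1$ to $h=1$ has trace functions $\Phi_\nu$.

On $U=V^\circ\times V^*\times\mathbb T$ consider the sheaf
\[
\cL=\cF_1(\theta)\otimes\cL_\xi(x)\otimes\cL_\psi(\langle m,x/Q-\theta\rangle).
\]
By orthogonality, the sum of its trace function over $U(k_\nu)$ is $q^{\nu(M+1)}(T(\nu)-T_0(\nu))$. In Section \ref{sec:vanishing} we prove the following.

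\begin{prop}\label{prop:vanishing}
For $\xi$ as in Proposition \ref{prop:main}, we have $H^i_c(U_{\bar k},\cL)=0$ for $i>2M+D+6\delta+5$.
\end{prop}

Deligne's theorem \cite[3.3.1]{Del} then gives
\begin{equation}\label{eq:weight}
T(\nu)-T_0(\nu)=O\big(q^{\nu(D/2+3\delta+2)}\big)\qquad(\nu\to\infty),
\end{equation}
with an implied constant that may depend on everything except $\nu$.

\section{Hecke Lines and Higgs Fields}\label{sec:higgs}

In this section and the next we work over $\bar k$. Let $\alpha_1,\dots,\alpha_D$ be the roots of $Q$, and let $\ev_i\in V^*$ be the class of $1/(t-\alpha_i)$. Put $z_i=\langle m,\ev_i\rangle=m(\alpha_i)$. Any $M+1$ or fewer of the $\ev_i$ are linearly independent. For $S\subset\{1,\dots,D\}$ define
\[
\Sigma_S=\Big\{m\in V^\circ:\sum_{i\in S}\ord_{\alpha_i}m\ge M-2\delta\Big\}.
\]
Its image in $\PP(V)$ is a finite union of linear spaces of dimension $2\delta$.

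Fix $S$ and a point $m_0\in V^\circ\smallsetminus\Sigma_S$. Let $I$ be the set of $i\in S$ for which $\alpha_i$ is a multiple root of $m_0$, and $J$ the set for which it is a simple root. Then
\begin{equation}\label{eq:range}
2|I|+|J|<2r-\delta-2 .
\end{equation}
Let $\Pi$ be the span of the $\ev_i$ with $i\in I$, and choose a complement $V'$ to it in $V^*$.

The sheaf $\cF$ vanishes on $\Pi\times H$. Indeed, let $\theta=\sum_{I}x_i/(t-\alpha_i)$. The vector $\prod_I(t-\alpha_i)\cdot(N\theta,1)$ defines a nonzero map $\cO(r-|I|)\to E_{\theta,h}$. Since $r-|I|>j$ by \eqref{eq:range}, the bundle is not isomorphic to $E_0$.

We may thus discard $\Pi$. Writing $\theta=\theta'+\sum_Ix_i\ev_i$, we embed
\[
V^*\smallsetminus\Pi=(V'\smallsetminus\{0\})\times\A^I\ \subset\ (V'\smallsetminus\{0\})\times(\PP^1)^I .
\]
Consider a point of the larger space, and let $I_\infty$ be the set of $i$ for which $x_i=\infty$. Near it we use the coordinates
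\[
y_i=1/x_i\quad(i\in I_\infty),\qquad \theta''=\theta'+\sum_{I\smallsetminus I_\infty}x_i\ev_i .
\]
Here $\theta''$ lies in a complement $V''$ to the span of the $\ev_i$, $i\in I_\infty$, and $\theta''\notin\Pi$. The point has $y=0$. Put
\[
\cT=V^\circ\times H\times(V''\smallsetminus\Pi)\times\A^{I_\infty},\qquad z=\langle m,\theta''\rangle,
\]
so that $\langle m,\theta\rangle=z+\sum_{I_\infty}z_i/y_i$.

The family $E_{\theta,h}$ extends over $\cT$, as follows. Lift $V''$ linearly to Laurent series. Let $E$ be given by $g_\infty=u(N\theta'')\tau_rh$, by $h$ at the zeros of $N$, and at $\alpha_i$, for $i\in I_\infty$, by the lattice
\[
\cO_{\alpha_i}e_1+\cO_{\alpha_i}(t-\alpha_i)e_2+\cO_{\alpha_i}\Big(y_ie_2-\frac{N}{t-\alpha_i}e_1\Big).
\]
These lattices are Hecke modifications of the fixed lattice spanned by $e_1$ and $(t-\alpha_i)e_2$. Call $E'\subset E$ the bundle with these fixed lattices. When no $y_i$ vanishes, the matrix $u\big(N\sum_{I_\infty}x_i/(t-\alpha_i)\big)$ is an isomorphism $E\to E_{\theta,h}$ that preserves the second coordinate. When $y_i=0$, the lattice has basis $(t-\alpha_i)^{-1}e_1$, $(t-\alpha_i)e_2$.

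The bundle $E'$ is an extension of $\cO(r-|I_\infty|)$ by $\cO(-r)$. Hence $H^1(E'(r-1))=H^1(E(r-1))=0$. The second projection maps $H^0(E'(r-1))$ isomorphically onto the polynomials of degree less than $2r$ that vanish at the $\alpha_i$, $i\in I_\infty$. On $E/E'$ it induces $\diag(y_i)$. It follows that
\begin{equation}\label{eq:omega}
\omega_1=\omega_{\rm st}\prod_{i\in I_\infty}y_i
\end{equation}
generates $\det H^0(E(r-1))$ on all of $\cT$.

\begin{prop}\label{prop:smooth}
The map
\[
\Psi=\big(E,\ z,\ (y_i)_{I_\infty},\ (z_i)_{I\cup J}\big):\ \cT\to\cB\times\A^1\times\A^{I_\infty}\times\A^{I\cup J}
\]
is smooth at every point with $m=m_0$ and $y=0$.
\end{prop}

\begin{proof}
The $y_i$ are coordinates on both sides. So it suffices to show that, for $y=0$, variations of $m,h,\theta''$ map onto $H^1(\End E(-\fn))\oplus\bar k\oplus\bar k^{I\cup J}$. Let $(\varphi\,dt,\lambda,(\lambda_i))$ be a linear form that annihilates the image. We show that it is zero.

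By Serre duality, $\varphi\,dt$ is a Higgs field, that is, a section of $\End E\otimes\Omega(\fn)$. Concretely, $\varphi=(\varphi_{ab})$ is a matrix of rational functions such that $N\varphi$ preserves the lattice at every finite point, and $g_\infty^{-1}\varphi g_\infty$ has entries of degree at most $l-2$. It pairs with a variation $\dot g_\beta$ of the matrices $g_\beta$ by summing the residues of $\tr(\dot g_\beta g_\beta^{-1}\varphi)\,dt$. Put
\[
\varphi'=u(-N\theta'')\varphi\,u(N\theta''),\qquad w=N\varphi_{21},\qquad v=N\varphi'_{12}.
\]
The conditions on $\varphi$ have these consequences. The function $w$ lies in $V$ and vanishes doubly at $\alpha_i$ for $i\in I_\infty$. The function $N\varphi_{12}$ has at most double poles at these points and no other finite pole. The function $N^2\det\varphi$ is a polynomial. Finally,
\begin{equation}\label{eq:degv}
\deg v\le\delta-2-2r=-(M-2\delta+4).
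\end{equation}

We now vary the three parameters in turn. Varying $h$ shows that $\varphi_{11}$ and $\varphi_{22}$ are regular at the zeros of $N$, and hence are polynomials. It also shows that $\varphi'_{11}dt$ and $\varphi'_{22}dt$ are regular at $\infty$. Varying $\theta''$ shows that $w$ and $\pm\lambda m_0$ agree as linear forms on $V''$. Both vanish on $\ev_i$ for $i\in I_\infty$, so
\[
w=\pm\lambda m_0 .
\]
Varying $m$ gives
\begin{equation}\label{eq:mvar}
\lambda\theta''+\sum_{i\in I\cup J}\lambda_i\ev_i=0 .
\end{equation}

Suppose that $\lambda=0$. Then all the $\lambda_i$ vanish, by \eqref{eq:mvar} and \eqref{eq:range}. Also $\varphi_{21}=0$, so $\varphi$ and $\varphi'$ have the same diagonal. The differentials $\varphi_{11}dt$ and $\varphi_{22}dt$ are then regular on $\PP^1$, and so vanish. Thus $v=N\varphi_{12}$ has at most $2|I|$ finite poles, counted with multiplicity. By \eqref{eq:degv} and \eqref{eq:range} we get $v=0$. So $\varphi=0$, as required.

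Suppose that $\lambda\ne0$. By \eqref{eq:mvar} we may choose our lifts so that, at the given point,
\[
\theta''=\sum_{i\in I\cup J}\frac{b_i}{t-\alpha_i}.
\]
Since $\theta''\notin\Pi$, there is $i_1\in J$ with $b_{i_1}\ne0$. The product $\theta''w$ is a polynomial, because $m_0$ vanishes at $\alpha_i$ for all $i\in I\cup J$. Therefore
\[
\varphi'_{11}=\varphi_{11}-\theta''w\qquad\text{and}\qquad\varphi'_{22}=\varphi_{22}+\theta''w
\]
are polynomials. The corresponding differentials are regular at $\infty$, so both vanish. It follows that
\[
v=N\big(\varphi_{12}+N\theta''(\varphi_{11}-\varphi_{22})-(N\theta'')^2\varphi_{21}\big)=N\varphi_{12}+(N\theta'')^2w .
\]
At $\alpha_{i_1}$ the first term is regular. The second has a pole there, as $w$ has only a simple zero. So $v\neq0$.

By \eqref{eq:degv}, the function $v$ has at least $M-2\delta+4$ finite poles, counted with multiplicity. They all lie among the $\alpha_i$ with $i\in I\cup J$. But $vw=-N^2\det\varphi$ is a polynomial, so each pole of $v$ is a zero of $m_0$ of at least the same order. This contradicts $m_0\notin\Sigma_S$.
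\end{proof}

\section{The Vanishing of Cohomology}\label{sec:vanishing}

Over $\bar k$ write $x/Q=\sum x_i/(t-\alpha_i)$. This identifies $\mathbb T$ with $\Gm^D$, and $\cL_\xi$ with a product of Kummer sheaves $\cL_{\xi_i}(x_i)$. The hypothesis on $\xi$ says that $\cL_{\xi_i}\not\cong\cL_\zeta$ for every $i$. On the $z_i$-line define
\[
\cK_i=R\pr_!\big(\cL_{\xi_i}(x_i)\otimes\cL_\psi(x_iz_i)\big)[1],
\]
where $\pr$ forgets $x_i$. By \cite[1.4.3.2]{Lau}, this is the derived direct image of $\cL_{\overline\xi_i}$ under $\Gm\to\A^1$, whether or not $\xi_i$ is trivial. Thus $\cK_i$ lives in degrees $0$ and $1$, it is lisse of rank one in degree $0$ away from the origin, and its $!$-restriction to the origin is zero. Scaling $z_i$ by $\lambda$ twists it by $\cL_{\overline\xi_i}(\lambda)$. Put $\cK_S=\bigotimes_{i\in S}\cK_i(z_i)$, and write $\cK$ when $S=\{1,\dots,D\}$.

On $V^\circ\times H$ let $\cA=R\pr_!(\cF\otimes\cL_\psi(-\langle m,\theta\rangle))$, where $\pr$ forgets $\theta$. Let $\rho:V^\circ\times H\to\PP(V)\times H$ be the quotient map, and put
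\[
\cG=R\rho_!(\cA\otimes\cK).
\]
Then
\begin{equation}\label{eq:stalk}
R\Gamma(\PP(V),\cG|_{h=1})=R\Gamma_c(U,\cL)[D].
\end{equation}
By base change and homogeneity, $\rho^*\cG=\cA'\otimes\cK$. Here $\cA'$ is obtained from $\cA(\lambda m)\otimes\cL_\eta(\lambda)$ by taking the direct image with compact supports along $\lambda\in\Gm$, and $\eta=\prod\overline\xi_i$. Equivalently,
\[
\cA'=R\pr_!\big(\cF\otimes\mathcal E(\langle m,\theta\rangle)\big)
\]
for a certain complex $\mathcal E$ on $\A^1$. Since $\cF$ is a sheaf on a variety of dimension $M+1+2\delta$, (P1) and (P2) give
\begin{equation}\label{eq:semi}
\cA'\in\pD B,\qquad B=2M+2\delta+4 .
\end{equation}

\begin{prop}\label{prop:clean}
Let $i_0\in S$, and let $\ii$ be the inclusion of the hyperplane $z_{i_0}=0$. Then $\ii^!(\cA'\otimes\cK_S)$ vanishes outside $\Sigma_S\times H$.
\end{prop}

\begin{proof}
Fix $m_0\notin\Sigma_S$ on the hyperplane, and use the notation of Section \ref{sec:higgs}. Note that $i_0\in I\cup J$. Let $\mathcal P$ be the quotient of $(V'\smallsetminus\{0\})\times(\PP^1)^I$ by simultaneous scaling. It is a bundle over $\PP(V')$ with fiber $(\PP^1)^I$, so it is proper.

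Let $\cM$ be the direct image with compact supports of $\cF\otimes\mathcal E\otimes\cK_S$ from $V^\circ\times H\times(V^*\smallsetminus\Pi)$ to $V^\circ\times H\times\mathcal P$. As $\cF$ vanishes on $\Pi\times H$, the direct image of $\cM$ on $V^\circ\times H$ is $\cA'\otimes\cK_S$. By (P3) and proper base change, it suffices to show that $\ii^!\cM$ has zero stalk at each point above $m_0$. We may pull back to the smooth chart $\cT$, and consider a point with $y=0$.

Let $\mu\in\Gm$ act on $\tilde\cB$ by composing the trivialization along $\fn$ with $\diag(\mu^{-1},1)$. The matrix $\diag(\mu,1)$ gives an isomorphism $\mu\cdot(E_{\theta,h},\omega_{\rm st})\cong(E_{\mu\theta,h},\omega_{\rm st})$. On $\tilde\cB\times\A^1$, with coordinates $(b,z)$, define
\[
\cN=R\pr_!\big(\cW(\mu\cdot b)\otimes\mathcal E(\mu z)\big),
\]
where $\pr$ forgets $\mu$. It transforms under scaling of $\omega$ just as $\cW$ does. By base change, the pullback of $\cM$ to $\cT$ is the extension by zero, from the open set $\prod y_i\neq0$, of
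\[
\cN\big((E,\omega_{\rm st}),\langle m,\theta\rangle\big)\otimes\cK_S .
\]
On $\tilde\cB\times\A^1\times\A^{I_\infty}\times\A^{I\cup J}$ let $\cM_0$ be the extension by zero, from $\prod y_i\ne0$, of
\[
\cN\Big(b,\ z+\sum_{i\in I_\infty}\frac{z_i}{y_i}\Big)\otimes\bigotimes_{i\in I_\infty}\cL_\zeta(y_i)\otimes\bigotimes_{i\in I\cup J}\cK_i(z_i).
\]
Lift $\Psi$ to a map from $\cT\times\Gm$ to this space, by taking $b=(E,\epsilon\omega_1)$ for $\epsilon\in\Gm$. The lift is a base change of $\Psi$, so it is smooth near our point by Proposition \ref{prop:smooth}. The remaining factors $\cK_i$, with $i\in S\smallsetminus(I\cup J)$, are lisse near $m_0$. By \eqref{eq:omega}, the pullbacks of $\cM_0$ and $\cM$ therefore differ only by a lisse twist of rank one. By (P3), we need only show that $\ii^!\cM_0$ has zero stalk at points where all the $y_i$ and $z_i$ vanish.

If $i_0\notin I_\infty$, then $\cM_0$ is the external product of $\cK_{i_0}$ with a complex in the other variables. So $\ii^!\cM_0=0$.

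If $i_0\in I_\infty$, let $\lambda\in\Gm$ act by scaling $y_{i_0}$ and $z_{i_0}$ together. This twists $\cM_0$, and hence $\ii^!\cM_0$, by $\cL_{\zeta\overline\xi_{i_0}}(\lambda)$. That sheaf is nontrivial by hypothesis, so the stalks of $\ii^!\cM_0$ at fixed points of the action are zero. The points in question are fixed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
We first claim that
\begin{equation}\label{eq:outside}
\cA'\otimes\cK_S\in\pD B\quad\text{outside }\Sigma_S\times H .
\end{equation}
For $S=\emptyset$ this is \eqref{eq:semi}. Otherwise take $i_0\in S$, and let $\jj$ be the affine open immersion $z_{i_0}\ne0$. By Proposition \ref{prop:clean}, outside $\Sigma_S\times H$ our complex is $R\jj_*$ of a lisse twist of $\jj^*(\cA'\otimes\cK_{S\smallsetminus\{i_0\}})$. Since $\Sigma_{S\smallsetminus\{i_0\}}\subset\Sigma_S$, the claim follows by induction and (P2).

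Now let $m_0\in V^\circ$ be arbitrary, and let $S_0=\{i:m_0(\alpha_i)=0\}$. Remove $2\delta+1$ elements from $S_0$, or all of them if there are fewer, to obtain a set $S$. Then $m_0\notin\Sigma_S$. Near $m_0$, the complex $\cK$ is the tensor product of $\cK_S$ with a complex in degrees at most $2\delta+1$. So \eqref{eq:outside} shows that $\cA'\otimes\cK\in\pD{B+2\delta+1}$ everywhere. By (P1),
\[
\cG\in\pD{B+2\delta}.
\]

Let $\ii$ and $\jj$ be the inclusions in $\PP(V)\times H$ of the hyperplane $z_1=0$ and of its complement. Let $\pi$ be the projection to $H$, and consider the triangle
\[
\ii_*\ii^!\cG\longrightarrow\cG\longrightarrow R\jj_*\jj^*\cG .
\]
The maps $\jj$ and $\pi\circ\jj$ are affine. Thus both $R\jj_*\jj^*\cG$ and its direct image under $\pi$ lie in $\pD{B+2\delta}$. In particular $\ii_*\ii^!\cG\in\pD{B+2\delta+1}$. By Proposition \ref{prop:clean} with $S=\{1,\dots,D\}$, the support of this last complex is proper over $H$ with fibers of dimension at most $2\delta$. So its direct image lies in $\pD{B+4\delta+1}$, and hence so does $R\pi_*\cG$. The stalk of $R\pi_*\cG$ at $h=1$ therefore lives in degrees at most $B+4\delta+1=2M+6\delta+5$. Now apply \eqref{eq:stalk}.
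\end{proof}

\section{Counting Eigenvalues}\label{sec:count}

To pass from \eqref{eq:weight} to a bound at $\nu=1$, we count the Frobenius eigenvalues in $T(\nu)$ and $T_0(\nu)$. We use three results over $\bar k$.
\begin{itemize}
\item[(B1)] A subvariety of $\A^a$ defined by $b$ equations of degree at most $2$ has total compactly supported Betti number at most $3\cdot4^{a+b}$ \cite[Theorem 12]{Ka2}.
\item[(B2)] A lisse sheaf of rank one and of finite order prime to $p$ has the same compactly supported Euler characteristic as the constant sheaf \cite[Corollaire 2.7]{Ill}.
\item[(B3)] Let $Y$ be smooth, of pure dimension $a$, and locally closed in an affine space. For a lisse sheaf on $Y$, restriction to a general hyperplane section is bijective on $H^i$ for $i<a-1$ and injective for $i=a-1$ \cite[Corollary 3.4.1]{Ka1}.
\end{itemize}

In the next lemma $Q=1$ is allowed. Let $R_1,R_2\ge0$ and $R=R_1+R_2\ge\deg Q$. Let $Y=Y(Q,R_1,R_2)$ be the variety of polynomial matrices $\beta=\sm a{a'}c{c'}$ such that
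\begin{itemize}
\item the two columns have degrees at most $R_1$ and $R_2$ respectively;
\item $\det\beta=Q$ and $\deg c=R_1$;
\item neither column vanishes at a root of $Q$.
\end{itemize}

\begin{lemma}\label{lem:betti}
Let $\cL'$ be a lisse sheaf on $Y$ of rank one and of finite order prime to $p$. Let $Y'\subset Y$ be defined by $b$ affine linear equations in the coefficients of $\beta$. Then the sum of the trace function of $\cL'$ over $Y'(k_\nu)$ has the form $\sum\pm\vartheta_i^\nu$, with $O_b\big((R+1)3^{\deg Q}64^R\big)$ terms.
\end{lemma}

\begin{proof}
The variety $Y$ is locally closed in $\A^{2R+4}$, and $\det\beta=Q$ consists of $R+1$ equations of degree $2$. We check that $Y$ is smooth. The derivative of these equations is the map on global sections induced by a map of sheaves
\[
\cO(R_1)^2\oplus\cO(R_2)^2\to\cO(R).
\]
The map of sheaves is surjective, because $\beta$ vanishes nowhere on $\PP^1$. Its kernel contains the trivial bundle $\mathfrak{sl}_2\cdot\beta$ with finite colength, and so has no $H^1$. Hence the derivative is surjective, and $Y$ is smooth of dimension $R+3$.

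At a root of $Q$ the matrix $\beta$ has rank one. So the vanishing of a column there is locally a single equation, and it follows that $Y$ is affine.

By inclusion and exclusion, we may replace $Y'$ by the $2^b$ affine open subsets of $Y$ on which some of the linear equations are required to fail. Let $Z$ be one of these, and let $Z_i$ be its general linear section of dimension $i$. The cohomology of $Z_i$ vanishes above degree $i$. Together with (B3), this gives
\[
\dim H^i(Z,\cL'^\vee)\le\dim H^i(Z_i,\cL'^\vee)\le|\mathrm{EP}(Z_i)|+|\mathrm{EP}(Z_{i-1})|,
\]
where $\mathrm{EP}$ is the Euler characteristic. By Poincar\'e duality and (B2), we may compute $\mathrm{EP}$ with compact supports and constant coefficients.

Now remove the open conditions defining $Z_i$ by inclusion and exclusion. The two columns cannot vanish at the same root of $Q$, so this produces at most $2^{b+1}3^{\deg Q}$ terms. Each is a subvariety of an affine space of dimension at most $2R+4$, defined by $R+1$ equations of degree at most $2$. By (B1) we get $\mathrm{EP}(Z_i)\ll_b3^{\deg Q}64^R$. Poincar\'e duality and the trace formula complete the proof.
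\end{proof}

\begin{prop}\label{prop:count}
Suppose that $\delta<r\le D$. Then $T(\nu)-T_0(\nu)$ has the form $\sum\pm\vartheta_i^\nu$ with $O_\delta(D\,C^D)$ terms, where $C$ is as in Proposition \ref{prop:main}.
\end{prop}

\begin{proof}
The sum $T(\nu)$ runs over pairs $(\gamma,x)$, where we take $\deg x<D$. Put $\beta=\gamma\sm1{Nx}0Q$. The conditions in \eqref{eq:Phi} become
\[
\beta\equiv\gamma_0\diag(1,Q)\bmod N,\qquad \beta\diag(1,Q^{-1})\tau_r\in g_0K_l .
\]
They imply that $\beta\in Y(Q,r+j,D-r+j)$, and on that variety they amount to $O(\delta)$ affine linear equations. Conversely, at each root $\alpha$ of $Q$ the second column of a point of $Y$ is a nonzero multiple of the first. Calling the multiplier $N(\alpha)x(\alpha)$ defines a morphism $x:Y\to\mathbb T$, and recovers the pair $(\gamma,x)$. The entries $a$ and $c$ are coprime on $Y$. So Lemma \ref{lem:betti} applies to $\cL_\zeta(\Res(a,c))\otimes\cL_\xi(x)$, with $R=D+2j$. It gives $O_\delta(D\,192^D)$ terms.

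If $\xi$ is not principal, then $T_0(\nu)=0$. Otherwise the sum over $x$ in $T_0(\nu)$ equals $\prod_{i=1}^D(q^\nu-\epsilon_i^\nu)$ for certain roots of unity $\epsilon_i$, and this has $2^D$ terms. It remains to treat $\sum_\theta\Phi_\nu(\theta)$. This sum runs over the cosets $\gamma\,u(Nk_\nu[t])$ for which $\gamma\equiv\gamma_0\bmod N$ and the first column of $\gamma\tau_r$ is the first column of an element of $g_0K_l$. Indeed, each such coset occurs for exactly one $\theta\in V^*(k_\nu)$. Each coset has exactly one element in $Y(1,r+j,r+j+\deg N-1)$, and these elements are cut out by $O(\delta)$ affine linear equations. Here $R\le2D+O(\delta)$, so Lemma \ref{lem:betti} gives $O_\delta(D\,2^{12D})$ terms. Multiplying by $2^D$ proves the proposition.
\end{proof}

\section{The Lindel\"of-type Bound}\label{sec:final}

\begin{proof}[Proof of Proposition \ref{prop:main}]
If $r\le\delta$, then by \eqref{eq:support} only $O_f(1)$ polynomials $m$ contribute, and all have bounded degree. The bound $|g(m,\xi)|\le|mQ|^{1/2}$ then suffices.

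Let $\delta<r\le D$. By Lemma \ref{lem:pieces} it is enough to estimate $T(1)-T_0(1)$. Collect equal terms in Proposition \ref{prop:count}, so that
\[
T(\nu)-T_0(\nu)=\sum_i n_i\vartheta_i^\nu,\qquad \sum_i|n_i|\ll_\delta D\,C^D,
\]
where the $\vartheta_i$ are distinct and the $n_i$ are nonzero. The generating series of this sequence has a pole at each $\vartheta_i^{-1}$. So \eqref{eq:weight} forces $|\vartheta_i|\le q^{D/2+3\delta+2}$. Now take $\nu=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first reduce to the case $(Q,N)=1$. Put $Q_1=(Q,N)$, and let $\chi_1$ be the component of $\chi$ modulo $Q_1$. The function
\[
g\mapsto\frac1{g(1,\overline\chi_1)}\sum_{x\in(k[t]/Q_1)^\times}\overline\chi_1(x)f(u(Nx/Q_1)g)
\]
is a cusp form of level $N$, since $Nx/Q_1$ is a polynomial. Its coefficients are $\chi_1(m)A(m)$, and there are finitely many such forms. As $Q$ is squarefree, $Q/Q_1$ is prime to $N$. So we may assume $(Q,N)=1$. If $Q=1$, the sums over $\deg m=d$ are $q^{d/2}f_\epsilon(\tau_r)$ in the notation of Lemma \ref{lem:fe}. They vanish for large $d$, because $f_\epsilon$ has compact support.

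Let $D=\deg Q\ge1$. Since $\chi$ is primitive, no component $\chi_P$ is trivial. So $\xi=\chi\kron\cdot Q$ satisfies the hypothesis of Proposition \ref{prop:main}. That proposition and Lemma \ref{lem:fe} give
\[
\sum_{\substack{m\text{ monic}\\ \deg m=d}}A(m)\chi(m)\ll_f D\,C^Dq^{d/2}.
\]
By Lemma \ref{lem:fe} and \eqref{eq:support}, the sum vanishes for $d>2D+O_f(1)$. Summing over $d$, we obtain
\[
L(s,f,\chi)\ll_f D^2C^D\qquad\text{for }\operatorname{Re}(s)=\tfrac12 .
\]
In all cases $D^2C^D\ll2^{14D}=|Q|^{14/\log_2q}$. If $\overline\chi\ne\kron\cdot Q$, then $\xi$ is not principal. In that case $C=192$ and $D^2C^D\ll2^{8D}=|Q|^{8/\log_2q}$.
\end{proof}

\end{document}
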